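\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\g}{\mathfrak g}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\operatorname{err}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\main}{\mathsf{main}}
\newcommand{\home}{\mathsf{home}}
\newcommand{\halt}{\mathsf{halt}}
\newcommand{\test}{\mathsf{test}}
\newcommand{\start}{\mathsf{start}}
\newcommand{\proof}{\noindent{\bf Proof: }}
\newcommand{\proofof}[1]{\medskip\noindent{\it Proof of #1:} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
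\newtheorem{coro}{Corollary}
\newtheorem{Defi}{Definition}

\title{\bf Classifying generic constrained random walks.\\ Undecidability on open sets of parameters.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{{\bf Keywords:} positive recurrence, computability, generic parameters, self-simulation.}

\begin{abstract}
We study constrained homogeneous random walks in $\Z_+^d$. The known undecidability results for this model use exactly tuned, degenerate transition probabilities, so they leave room for a classification of almost all walks. We prove that no such classification exists. In one fixed dimension we assign to each instance of the halting problem a nonempty \emph{open} set of walks, in which every admissible jump has positive probability. These walks are all positive recurrent or all transient, according to the answer. Hence any algorithm which never gives a wrong verdict on stability gives no verdict at all on some open set. Finiteness of the stationary mean is undecidable in the same sense, even for walks known to be stable. The proof rests on a piecewise linear machine which simulates itself and, in doing so, squares the errors in its own coefficients.
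\end{abstract}

\section{Introduction}

A constrained homogeneous random walk moves in the orthant $\Z_+^d$ by steps to neighboring points, and the law of a step depends only on which coordinates are currently zero. Such walks are a basic model for Markovian queueing networks. In a given dimension they form a finite-dimensional polytope, and the central problem of the subject is to say which points of this polytope are positive recurrent, or stable.

The classical answers concern \emph{generic} walks. The criteria of Malyshev \cite{M72} for $d=2$, of Menshikov \cite{Men74} for $d=3$ and of Ignatyuk and Malyshev \cite{IM} for $d=4$ are given by strict inequalities, with critical parameter values set aside or treated separately. For general $d$, Malyshev \cite{M93} proposed to read stability from a piecewise linear dynamical system attached to the walk; see also the book \cite{FMM}. The fluid models of Rybko and Stolyar \cite{RS} and Dai \cite{Dai} play the same role for queueing networks.

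Gamarnik \cite{G02} proved that no algorithm decides stability for \emph{all} walks. In \cite{G07} he proved that stationary probabilities and large deviation rates cannot be computed exactly, even when a Lyapunov function is supplied. Gamarnik and Katz obtained undecidability results for deterministic priority networks \cite{GK09} and for the Skorokhod problem \cite{GK10}. Recently Baeumer and Kresin \cite{BK} did so for Hawkes processes, where the simulated computation also has to survive random fluctuations.

Each of these reductions produces a single, exactly specified system. The walks of \cite{G02} are deterministic. In \cite{G07} the question whether $\pi(0)\le r$ is hard only because equality may hold, since that paper also shows how to approximate $\pi(0)$. These results are therefore compatible with the classical program. They do not exclude an algorithm which settles stability outside a null set of parameters, nor a family of Lyapunov functions which certifies every walk in the interior of the stability region. As transition probabilities are never known exactly, either would be a satisfactory answer.

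There is reason to expect such an answer. Moore \cite{Moore} conjectured that finite-dimensional systems capable of universal computation are neither stable under perturbation nor generic. Asarin and Bouajjani \cite{AB} showed that reachability is decidable for systems which tolerate small perturbations varying arbitrarily in time. Robust simulations of Turing machines are known on unbounded spaces, see Gra\c{c}a and Zhong \cite{GZ}, but they work by rounding away errors of bounded absolute size. For a random walk, a change of $\eps$ in the transition probabilities displaces a trajectory of length $L$ by about $\eps L$. Every register is thus corrupted in its leading digits, however large it is made.

\section{Our results}

We show that the classification problem remains unsolvable for generic walks. There is a fixed dimension $d$ in which every instance of the halting problem can be converted into a nonempty open subset of the full polytope of walks. If the machine halts, all walks in this set are transient, and otherwise they are all positive recurrent. A second reduction interchanges the two outcomes (Theorem~\ref{th:stab}). Consequently every effective sufficient condition for stability misses an open set of stable walks, and likewise for transience (Corollary~\ref{cor}). In particular, stability cannot be decided for almost every walk, or even for a dense set of walks.

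We also obtain a result on stationary distributions. A third reduction produces open sets consisting of stable walks only, whose stationary mean is infinite exactly when the machine halts (Theorem~\ref{th:mean}).

The main new ingredient is a deterministic statement, Theorem~\ref{th:machine}. It gives a piecewise linear machine which performs an arbitrarily long computation correctly after all of its matrices are perturbed in an arbitrary, time-independent way. The tolerance depends on the input but not on the running time. Three earlier ideas enter the proof. Systematic errors are cancelled to first order, and the cancellation is iterated, as in quantum control \cite{KLV} and in the inverse-free Solovay--Kitaev algorithm \cite{BG}. There the correcting sequence is supplied by an error-free controller, while here the perturbed system must generate it. We achieve this by self-simulation, the principle behind G\'acs's reliable cellular automaton \cite{Gacs}. Finally, as in \cite{BK}, random fluctuations are made harmless by letting the scale grow geometrically.

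Sections~\ref{sec:model} and~\ref{sec:machines} define the walks and the machines. Section~\ref{sec:main} states the undecidability theorems and derives them from one proposition. Section~\ref{sec:self} constructs the self-correcting machine, and Section~\ref{sec:embed} uses it to prove the proposition. Section~\ref{sec:concl} lists open problems.

\section{Constrained random walks. Perturbations and drift estimates}\label{sec:model}

The \emph{face} of $q\in\Z_+^d$ is the set $\Lambda=\{i:q_i>0\}$. A jump $\Delta\in\{-1,0,1\}^d$ is \emph{admissible} for $\Lambda$ if $\Delta_i\ge0$ for all $i\notin\Lambda$. A constrained homogeneous random walk $Q(t)$ is specified by a probability distribution $p(\Lambda,\cdot)$ on the admissible jumps, for each $\Lambda$. Let $\cP_d$ be the polytope of all such $p$. When we prescribe a \emph{velocity} $v\in[-1,1]^d$ on a face, we mean that, independently for each $i$, coordinate $i$ moves by the sign of $v_i$ with probability $|v_i|$ and otherwise stays put. Throughout, $\|\cdot\|$ is the maximum norm or the associated operator norm.

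\begin{Defi}
An $\eps$-perturbation of $p\in\cP_d$ is a walk $(1-\eps)p+\eps r$ with $r\in\cP_d$. We write $\cO(p,\eps)$ for the set of those in which $r$ gives positive probability to every admissible jump.
\end{Defi}

The set $\cO(p,\eps)$ is nonempty and open in $\cP_d$, and its elements are irreducible. We realize a perturbation by declaring each step, independently, to be a \emph{fault} with probability $\eps$. Faults follow $r$ and the other steps follow $p$.

Given a large parameter $L$, ``with high probability'' means with probability $1-O(\exp(-L^{1/10}))$. Let $V(t)$ be an adapted process with bounded increments. By Azuma's inequality and a union bound, with high probability $V(t)-V(0)$ is within $(L+t)^{0.6}$ of the sum of its conditional drifts for all $t$. Suppose that, up to some stopping time, the drift is at most $-c<0$ whenever $V>0$. Then on this event, and up to that time,
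\begin{equation}\label{eq:d1}
V(t)\le\max(V(0)-ct,0)+O\big((L+t)^{0.6}\big).
\end{equation}
If in addition $V\ge0$ and the drift is $O(\eps)$ when $V=0$, then
\begin{equation}\label{eq:d2}
\#\{t'<t:V(t')>0\}=O\big(V(0)+\eps t+(L+t)^{0.6}\big).
\end{equation}
For (\ref{eq:d1}), sum the drifts since the last time $V\le0$. For (\ref{eq:d2}), sum them from time $0$.

\section{Counter machines and linear machines}\label{sec:machines}

A counter machine is a finite program acting on finitely many nonnegative integers. It can increment a counter, decrement a positive counter, and branch on whether a counter is zero. We use the following classical fact \cite{Minsky}.

\begin{theorem}\label{th:minsky}
There is a counter machine $M$ for which the set $H$ of integers $m\ge0$ such that $M$ halts from the counter values $(m,0,\ldots,0)$ is undecidable.
\end{theorem}

Since $H$ is recursively enumerable, its complement is not.

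Let $R=\Z[1/2]$, let $n$ be a power of two, and let $\Gamma=GL_n(R)$. The ring $R$ is Euclidean with units $\pm2^k$. So $\Gamma$ is generated by the diagonal sign matrices, the matrices $d_i$ which double coordinate $i$, and the matrices $t_{ij}=1+\e_{ij}$, where $\e_{ij}$ denotes a matrix unit. Let $\g$ be the module of traceless matrices over $R$. As $n$ is a unit, the form $\tr(EF)$ identifies $\g$ with its dual. We write $g^*E=g^{-1}Eg$, so that $(gh)^*=h^*g^*$. A \emph{cone} is the set of positive multiples of a compact subset of $\R^n\setminus\{0\}$. It need not be convex.

\begin{Defi}
A linear machine is a finite directed graph, whose vertices are called states, with the following data. The edges leaving a state are the leaves of a binary decision tree, each node of which tests the sign of a rational linear form on $\R^n$. Each edge $e$ carries a matrix $A_e\in\Gamma$ and a cone $K_e$, its guard, on which the tests leading to $e$ hold at least as weak inequalities.

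An $\eps$-perturbation of the machine replaces each $A_e$ by a real matrix $\tilde A_e=c_eA_e(1+E_e)$ with $c_e>0$, $\tr E_e=0$ and $\|E_e\|\le\eps$. A path $e_1e_2\ldots$ is a run from $x_0$ if the vectors $x_t=\tilde A_{e_t}x_{t-1}$ satisfy $x_{t-1}\in K_{e_t}$ for all $t$.
\end{Defi}

Every matrix close to a positive multiple of $A_e$ has the stated form. For a path $w=e_1\ldots e_l$ put $A_w=A_{e_l}\cdots A_{e_1}$ and
\[
\err(w)=\sum_{t=1}^l(A_{e_{t-1}}\cdots A_{e_1})^*E_{e_t}.
\]
The perturbed product along $w$ is a positive multiple of $A_w(1+\err(w)+O(\eps^2))$, and
\begin{equation}\label{eq:cocycle}
\err(ww')=\err(w)+A_w^*\err(w').
\end{equation}

\section{Stability and stationary moments. Undecidability on open sets}\label{sec:main}

We begin with an outline. The walk consists of a clock and an inner part. The clock passes a mass of size $L$ around three coordinates. Once per cycle the inner part is emptied and restarted, and it simulates $M$ for about $L$ time units. If the simulation halts, the inner part settles on a designated face $\Lambda^*$. The clock multiplies its mass by about $8$ or about $1/8$, depending on whether it sees this face. Since the inner part is restarted in each cycle, it need only behave correctly from the origin, and only with probability close to one.

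\begin{theorem}\label{th:stab}
There are a dimension $d$ and two algorithms, each of which on input $m$ returns a rational $p\in\cP_d$ and a rational $\eps\in(0,1)$, with the following properties.
\begin{enumerate}
\item[(a)] For the first algorithm, all walks in $\cO(p,\eps)$ are transient if $m\in H$, and all are positive recurrent if $m\notin H$.
\item[(b)] For the second, all walks in $\cO(p,\eps)$ are positive recurrent if $m\in H$, and all are transient if $m\notin H$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:mean}
In the same dimension there is a third such algorithm, for which every walk in $\cO(p,\eps)$ is positive recurrent. The stationary mean $\sum_q\|q\|\pi(q)$ of each of these walks is infinite if $m\in H$ and finite if $m\notin H$.
\end{theorem}

\begin{coro}\label{cor}
Let $\mathcal A$ be a recursively enumerable set of rational positive recurrent walks in $\cP_d$. Then some nonempty open set of positive recurrent walks is disjoint from $\mathcal A$. The same holds with ``transient'' in place of ``positive recurrent''.
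\end{coro}

\proof Use the first algorithm. The set of $m$ for which $\cO(p,\eps)$ meets $\mathcal A$ is recursively enumerable and disjoint from $H$. So it omits some $m\notin H$. For transience use the second algorithm. \qed

\noindent{\bf Remarks:}

1. The corollary applies to any class of Lyapunov functions, or other finite certificates, whose validity can be checked by an algorithm.

2. It also covers algorithms which read a real parameter through rational approximations and never err. If such an algorithm answers at some walk, it can be made to give the same answer at all nearby rational walks. So it gives no answer anywhere on some nonempty open set.

\medskip
The inner part is supplied by the next proposition, which is proved in Section~\ref{sec:embed}. Call a coordinate a \emph{reset} for a walk if it stays at zero when it is zero and if, when it is positive, every positive coordinate decreases by one and the others stay at zero.

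\begin{prop}\label{pr:inner}
There are a dimension $D$, a coordinate, and a face $\Lambda^*$ not containing it, with the following property. For each $\eta>0$ there is an algorithm which, given $m$ and $\rho\in\{1,1/45\}$, returns a rational $p^\circ\in\cP_D$ having this coordinate as a reset, and a rational $\eps^\circ>0$. Every $\eps^\circ$-perturbation of $p^\circ$, started at the origin, satisfies the following.
\begin{enumerate}
\item With probability at least $\rho\mathbf 1\{m\in H\}-\eta$, the fraction of $[0,t]$ spent on $\Lambda^*$ is at least $0.99$ for all large $t$.
\item With probability at least $1-\rho\mathbf 1\{m\in H\}-\eta$, the face $\Lambda^*$ is never visited.
\end{enumerate}
\end{prop}

\proofof{Theorems \ref{th:stab} and \ref{th:mean}} Take $\rho=1$ for the first two algorithms and $\rho=1/45$ for the third. Denote the reset by $u_3$ and call the other $D-1$ coordinates \emph{inner}. Add two coordinates $u_1,u_2$, so that $d=D+2$. Indices of $u$ are taken modulo $3$. The walk is in \emph{mode} $i$ if $u_i>0$ and $u_{i-1}=0$. Put
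\[
b_1=b_3=1,\qquad b_2=1/512,\qquad a_2=1/64,\qquad a_3=1 .
\]
For the first and third algorithms let $a_1=1$ when the $D$ old coordinates are on $\Lambda^*$, and $a_1=1/64$ otherwise. For the second algorithm exchange these two values. The walk $p$ is defined by three rules.
\begin{itemize}
\item In mode $i$ the velocities of $u_i,u_{i+1},u_{i-1}$ are $-b_i,a_i,0$.
\item If all $u_i$ are positive, each has velocity $-b_i$. If all are zero, they stay so.
\item In mode $1$ the inner coordinates move according to $p^\circ$. Outside mode $1$ the positive inner coordinates decrease by one and the others stay at zero.
\end{itemize}
Let $\eta$ be a small absolute constant, and let $\eps$ be the minimum of $\eps^\circ$ and a small absolute constant. Fix a walk in $\cO(p,\eps)$.

\emph{Stage} $i$ begins at a time when $u_{i-1}=0$ and lasts until $u_i=0$. Suppose all coordinates are $O(L)$ at its start. While $u_i>0$, the estimates (\ref{eq:d1}) and (\ref{eq:d2}) apply to $u_{i-1}$. So with high probability $u_{i-1}$ remains $o(L)$, and all but $O(\eps L)$ steps of the stage are made in mode $i$. Up to errors $O(\eps L)$, the stage then lasts $u_i/b_i$ steps, and $u_{i+1}$ gains the sum of $a_i$ over these steps.

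Call a state \emph{ready, of size $L$}, if $u_3=L$, $u_2=0$ and all other coordinates are at most $L/100$. A \emph{cycle} from such a state consists of stages $3$, $1$, $2$ in this order. It \emph{succeeds} if it avoids the origin and ends within $600L$ steps in a ready state of size $L'\in[L/9,9L]$. Let $\beta=\rho\mathbf 1\{m\in H\}$ for the first and third algorithms, and $\beta=\mathbf 1\{m\notin H\}$ for the second.

\begin{lemma}\label{le:cycle}
A cycle succeeds with high probability. For all large $L$, it succeeds with $L'\ge7L$ with probability at least $\beta-10^{-3}$, and it succeeds with $L'\le L/4$ with probability at least $1-\beta-10^{-3}$.
\end{lemma}

\proof Let $\bar a\in[1/64,1]$ be the average of $a_1$ over stage $1$, and let $L_1\in[L,1.01L]$ be the initial value of $u_1+u_3$. Up to $O(\eps L)$, the three stages last $L$, $L_1$ and $512\bar aL_1$ steps, and $L'=8\bar aL_1$. The inner coordinates are at most $3L$ when stage $2$ begins. That stage lasts at least $7L$ steps, none of them in mode $1$, so by (\ref{eq:d1}) it reduces them to $o(L)$. This proves the first assertion.

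Next we show that at the end $\sigma\ge L$ of stage $3$ all inner coordinates are zero with probability $1-O(\sqrt\eps)-o(1)$. With high probability each of them vanishes at some time before $L/2$, and $u_1>0$ on $[L/2,\sigma]$. Suppose one of them is positive at time $\sigma$, and let $\sigma-j$ be its last zero. Then at least half of the last $j$ steps are faults, and $u_3(\sigma-j)\le j$. Values $j>L/2$ contribute $o(1)$ by a union bound. While $u_1,u_3>0$ the drift of $u_3$ is below $-1/2$. So the expected number of times after $L/2$, and before $u_1$ or $u_3$ vanishes, at which $u_3\le j$ is at most $2j$. The remaining probability is therefore at most $\sum_j2j\,2^j\eps^{j/2}=O(\sqrt\eps)$.

During stage $1$ the drift of $u_2-u_3$ is at least $1/100$. Hence the expected time spent with $u_2=0$ is $O(1)$, and with probability $1-O(\eps)$ no fault occurs at such a time. Until such a fault, the $D$ old coordinates move as the perturbation of $p^\circ$ whose fault law is read from the faces with $u_1,u_2>0$. Proposition~\ref{pr:inner} applies to this walk. Up to $\eta+O(\sqrt\eps)+o(1)$, it gives probability at least $\beta$ to $\bar a\ge0.99$ and at least $1-\beta$ to $\bar a\le1/64+0.01$. The formula for $L'$ completes the proof. \qed

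\emph{Transience when $\beta=1$.} Run successive cycles from a ready state, with sizes $L_0,L_1,\ldots$, and stop at the first failure or when the size drops below a large constant $L_*$. Consider $1/L_k$, replaced by $1$ upon failure. By the lemma this is a supermartingale, because $1/7+9\cdot10^{-3}<1$. So we stop with probability at most $L_*/L_0$. For $L_0>L_*$ the walk avoids the origin forever with positive probability, and it is transient.

\emph{Stability when $\beta\le1/45$.} Let $j=1$ if $\beta=1/45$, and let $j\in\{1,2\}$ if $\beta=0$. The lemma gives
\begin{equation}\label{eq:contract}
\mathbb E[(L')^j;\text{ success}]\le\big(4^{-j}+9^j(\beta+10^{-3})\big)L^j\le L^j/2 .
\end{equation}
Now start from an arbitrary state of large norm $L$. For every inner coordinate $Q_i$, the drift of $Q_i-128u_2$ is at most $-1/2$ whenever $Q_i>0$. Indeed, under $p$ it is at most $1-2$ in mode $1$ and at most $-1+1/4$ elsewhere. By (\ref{eq:d1}), $Q_i\le128u_2+o(L)$ from time $3L$ up to any fixed multiple of $L$. Wait $3L$ steps, wait further until some $u_i$ vanishes, and then follow the stages until a stage $2$ has ended. With high probability this takes $O(L)$ steps, and all coordinates except $u_3$ are then $o(L)$. So the state has norm at most $L/4$, or it is ready with size between $L/4$ and $C_0L$, for an absolute constant $C_0$.

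In the first case stop. In the second, run $k$ further cycles, where $C_0^22^{-k}\le1/8$. Stop also as soon as one of these high probability events fails. By (\ref{eq:contract}) we obtain a stopping time $\sigma\le CL$ with
\[
\mathbb E\|Q(\sigma)\|^j\le L^j/2 .
\]
The interval $[0,\sigma)$ contributes $O(L^j)$ to $\sum_t\|Q(t)\|^{j-1}$. Iterating, the expectation of this sum up to the hitting time of a fixed finite set is $O(L^j)$. For $j=1$ this is positive recurrence. For $j=2$ it shows that the stationary mean is finite.

\emph{Infinite mean when $\beta=1/45$.} With positive probability an excursion from the origin reaches a given large ready state. It then makes $k$ successful cycles, each multiplying the size by at least $7$, with probability at least $(1/45-10^{-3})^k$. On that event $\sum_t\|Q(t)\|$ over the excursion is at least $49^k/2$, since the norm falls by at most one per step. As $49(1/45-10^{-3})>1$, this sum has infinite expectation. By the cycle formula the stationary mean is infinite. \qed

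\section{A linear machine which corrects its own coefficients}\label{sec:self}

Let $\cC=\{x\ne0:|x_i|\le5x_1\text{ for all }i\}$.

\begin{theorem}\label{th:machine}
There are a linear machine $U$ with states $\main$ and $\halt$, a computable sequence of rational vectors $x^{(m)}\in(0,1]^n$ with $x^{(m)}_1=1$, and constants $c,\gamma>0$, such that the following holds. The machine has no edge from a state to itself and at most one test per state, and $K_e\cup A_eK_e\subset\cC$ for all $e$. For each $m$ there is a path from $\main$, ending at $\halt$ if $m\in H$ and infinite otherwise, which is a run of every $c16^{-m}$-perturbation of $U$ from every $x$ with $\|x-x^{(m)}\|\le c16^{-m}$. Every test $\ell$ along this run satisfies $|\ell(x_t)|\ge\gamma\|x_t\|$.
\end{theorem}

We first define $U$, which contains an interpreter. We then build a much larger machine $U'$ which simulates $U$ and whose first order errors amount to a change of coordinates. Running $U'$ on the interpreter, an $\eps$-perturbation of $U$ simulates an $O(\eps^2)$-perturbation of $U$. The computation passes to the simulated copy after each step of $M$.

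\subsection{The machine $U$}

A coordinate $j\ge2$ holds the counter value $k$ when $x_j$ is roughly $16^{-k}x_1$. An increment divides $x_j$ by $16$ and a decrement multiplies it by $16$. A zero test reads the sign of $4x_j-x_1$, and its two edges carry the identity matrix.

Let $I=\{1,\ldots,\mu\}$. An \emph{instruction} is one of the following operations, where $i\notin I$:
\[
x_i\leftarrow2^{\pm1}x_i,\qquad x_i\leftarrow-x_i,\qquad x_i\leftarrow x_i\pm x_j\ \ (j\ne i),\qquad x_i\leftrightarrow x_j\ \ (j\in I).
\]
A \emph{flowchart} is a finite program made of instructions, tests of the sign of $x_n$, and stop nodes. Number the pairs (flowchart, node) effectively.

The \emph{interpreter} is a counter program on the counters $2,\ldots,\mu$. It starts in the state $\home$ with the number of a node in counter $2$ and its other counters zero. It computes the type of the node and the numbers of its successors, carries out the node, and returns to $\home$ with the number of the next node and the other counters zero. At a stop node it goes to $\halt$. Signs of $x_n$ are read in a single state $\test$, whose two edges carry the identity. Counter $\mu$ is a spare. If an instruction involves a coordinate $j$ with $1<j<\mu$, the interpreter moves counter $j$ to the spare, applies the instruction, and moves the counter back. Only fixed recursive functions have to be evaluated, so $\mu$ can be chosen independently of $n$.

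The \emph{main program} uses counters outside $I$. They hold the counters of $M$, the current state of $M$, a constant $c_*$, and scratch space. A \emph{round} starts in the state $\main$ and performs one step of $M$. If $M$ has halted, it goes to $\halt$. Otherwise it copies $c_*$ into counter $2$ and goes to $\home$. The value of $c_*$ will be chosen later. It is part of the initial vector and not of $U$, which avoids any circularity.

Fix a power of two $n\ge4\mu$ which accommodates all these counters. By inserting identity edges, arrange that no edge joins a state to itself and that states leading to $\halt$ have no test. The guard of $e$ is $\cC\cap A_e^{-1}\cC$, with the following additional restrictions. The two edges of a zero test require $x_j\ge x_1/3$ and $x_j\le x_1/5$ respectively. The two edges leaving $\test$ require $0\le\pm x_n\le x_1$. Let $\cS$ be the set of states other than $\halt$.

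\subsection{Two algebraic lemmas}

Given a finite set $\Sigma\subset\Gamma$, introduce an \emph{auxiliary edge} $(s,s',A)$ with matrix $A$ for all distinct $s,s'\in\cS$ and all $A\in\Sigma$. A \emph{triangle} $\tau$ is a pair of paths
\[
\pi_\tau=(s,s',A)(s',s'',B),\qquad\pi'_\tau=(s,s'',BA),
\]
where $s,s',s''$ are distinct and $A,B,BA\in\Sigma$. The first lemma says that triangles detect all errors other than changes of coordinates. It is an integral form of the familiar infinitesimal rigidity of $SL_n(\Z)$.

\begin{lemma}\label{le:rigid}
There is a finite $\Sigma$ containing the matrices of $U$ with the following property. There are traceless matrices $Y_s$, linear in the errors of the auxiliary edges, and $R$-linear maps $T_{f,\tau}:\g\to\g$, such that every auxiliary edge $f$ from $s$ to $s'$ satisfies, identically in the errors,
\[
E_f+\sum_\tau T_{f,\tau}\big(\err(\pi_\tau)-\err(\pi'_\tau)\big)=A_f^*Y_{s'}-Y_s .
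\]
\end{lemma}

\proof Let $\Sigma$ consist of all products of boundedly many generators of $\Gamma$ and their inverses, with a large enough bound. Let $N$ be the module of $R$-linear forms in the traceless matrices $E_f$, modulo the entries of all the differences $\err(\pi_\tau)-\err(\pi'_\tau)$. Work over the ring $R\oplus N$ with $N^2=0$. There the matrices $\tilde A_f=A_f(1+E_f)$ satisfy all triangle identities exactly. We must show that changes of coordinates $1+Y_s$ turn every $\tilde A_f$ into $A_f$. Since $n$ is a unit, the $Y_s$ may be normalized to be traceless.

The errors of the edges with matrix $1$ satisfy $E_{ss'}+E_{s's''}=E_{ss''}$. So they have the form $Y_{s'}-Y_s$ and can be removed. Triangles containing such an edge then show that $\tilde A_{(s,s',A)}$ depends only on $A$. Call it $\tilde A$. The map $A\mapsto\tilde A$ respects all short words in the generators. It therefore suffices to find one conjugation after which $\tilde A=A$ for the generators.

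The matrix $V=2^{-n}\sum_\sigma\tilde\sigma\sigma^{-1}$, summed over the sign matrices, satisfies $\tilde\sigma V=V\sigma$. So we may assume $\tilde\sigma=\sigma$. Write $\tilde t_{ij}=t_{ij}+F$. Then $F$ commutes with every $\sigma$ having $\sigma_i=\sigma_j$, so its only possible off-diagonal entries are $F_{ij}$ and $F_{ji}$. If $\sigma$ flips coordinate $i$ only, the relation $(\sigma t_{ij})^2=1$ gives $\sigma F\sigma=-t_{ij}^{-1}Ft_{ij}^{-1}$. This means that $F_{kk}=0$ for $k\ne i,j$ and $F_{ii}=F_{jj}=F_{ji}/2$. The $(j,k)$ entry of $\tilde t_{ij}\tilde t_{ik}=\tilde t_{ik}\tilde t_{ij}$ gives $F_{ji}=0$. Hence $\tilde t_{ij}=1+(1+a_{ij})\e_{ij}$ with $a_{ij}\in N$.

The commutator relation $[t_{ij},t_{jk}]=t_{ik}$ gives $a_{ij}+a_{jk}=a_{ik}$. So $a_{ij}=a_i-a_j$, and a diagonal conjugation makes $\tilde t_{ij}=t_{ij}$. Finally, $\tilde d_i$ commutes with the sign matrices and is thus diagonal. The relations $d_it_{ij}d_i^{-1}=t_{ij}^2$ make it a scalar multiple of $d_i$, and the scalar is $1$ because errors are traceless. \qed

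The second lemma realizes an arbitrary coefficient $T$ by repeating a path in several coordinate systems. The repetitions can be told apart by sign tests.

\begin{lemma}\label{le:sums}
Let $K$ be a nonempty cone, $\Pi$ a rational matrix of rank two, and $h,y$ nonzero rational linear forms with $y\Pi=0$ and $h\Pi>0$ on $K$. Let $T:\g\to\g$ be $R$-linear. Every neighborhood of $\Pi$ contains a finite set $\cG\subset\Gamma$ such that
\[
\sum_{g\in\cG}g^*=T,
\]
$h>0$ on each $gK$, and the ranges of $y/h$ on the cones $gK$ lie in pairwise disjoint closed intervals.
\end{lemma}

\proof Multiplying $\Pi$ and $\cG$ on the left by $P\in GL_n(\Z)$ only replaces $T$ by $TP^*$. So we may assume that the range of $\Pi$ is the plane spanned by $\e_1,\e_2$, that $h(\e_1)>0=h(\e_2)$, and that $y(\e_3)\ne0$. Put
\[
X=\e_{31},\qquad Z_0=\diag(1,1,0,\ldots,0),\qquad Z_\pm=\diag(1,1,\pm\kappa,\ldots,\pm\kappa),
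\]
where $\kappa$ is a small power of two. As $SL_n(R)$ is dense in $SL_n(\R)$, we can choose $v_0\in SL_n(R)$ with $Z_0v_0$ as close to $\Pi$ as we like.

Consider the $k\in SL_n(R)$ which preserve the plane and lie in a given small neighborhood of $1$. We claim that the matrices $kXk^{-1}$ span $\g$ over $R$. Take $k$ to be a product of factors $1+a\e_{1j}$ with $j\ne1$ and $1+a\e_{i3}$ with $i\ne3$. Then $kXk^{-1}$ is at most quadratic in each parameter $a$. Central differences, with a small power of two as the step, show that the span contains all iterated commutators of $X$ with these matrix units. Up to units of $R$, such commutators give successively $\e_{i1}$, then $\e_{ij}$ and $\e_{11}-\e_{ii}$, then $\e_{1i}$, for all distinct $i,j\ge2$. This proves the claim.

Fix a finite spanning family of such $k$, and consider all pairs $(k,v)$ with $k$ and $k'$ in the family and $v=k'^{-1}v_0$. The maps
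\[
\Psi_{k,v}(E)=\tr(kXk^{-1}E)\,v^{-1}Xv
\]
span the $R$-linear maps $\g\to\g$. Let $\Theta$ be the projection onto block diagonal matrices with blocks of sizes $2$ and $n-2$. Choose $r_{k,v}\in R$ with
\[
\sum_{k,v}\big(8v^*\Theta k^*-r_{k,v}\Psi_{k,v}\big)=T .
\]
Give the $i$-th pair the scale $\delta=16^{-i}\delta_0$, where $\delta_0$ is a small power of two, and put $u=\kappa r_{k,v}/(4\delta^2)$. This pair contributes to $\cG$ the eight matrices
\[
k(1+\lambda X)Z_+v,\ \ \lambda=\pm\delta,\ \pm(8+u)\delta,\qquad\quad
k(1+\lambda X)Z_-v,\ \ \lambda=\pm4\delta,\ \pm(7+u)\delta .
\]
We have
\[
(1+\lambda X)^*E=E+\lambda(EX-XE)-\lambda^2\tr(XE)X,\qquad Z_\pm^*X=\pm\kappa^{-1}X,\qquad Z_+^*+Z_-^*=2\Theta .
\]
The terms linear in $\lambda$ cancel. Since $1+8^2=4^2+7^2$, the sum of $\lambda^2$ over the first four matrices exceeds the sum over the last four by $4\delta^2u$. So the eight maps $g^*$ add up to $8v^*\Theta k^*-r_{k,v}\Psi_{k,v}$, and $\sum_{\cG}g^*=T$ for every $\kappa$.

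As $\kappa\to0$ these matrices tend to $k(1+\lambda X)Z_0v$ with $\lambda/\delta\in\{\pm1,\pm4,\pm7,\pm8\}$. If the family is close enough to $1$ and $\delta_0$ is small, each limit is close to $\Pi$. Moreover, on its image of $K$ we have $h>0$, and $y/h$ is within one percent of $\lambda y(\e_3)/h(\e_1)$. Any two of the limiting values of $\lambda$ differ in sign or by a factor of at least $8/7$. A small $\kappa$ therefore meets all requirements. \qed

\subsection{Cancelling the first order errors}

\begin{lemma}\label{le:cancel}
There is a linear machine $U'$ whose states include those of $U$, with the following properties.
\begin{enumerate}
\item For each edge $e:s\to s'$ of $U$ there is a path $w_e$ from $s$ to $s'$ in $U'$, with matrix $A_e$, which is an unperturbed run from every $x\in K_e$. If $s'\ne\halt$, then $\err(w_e)=A_e^*Y_{s'}-Y_s$, where the $Y_s$ are linear in the errors of $U'$.
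\item At each state other than $\halt$ some linear form is positive on $\cC$, on the outgoing guards, and on the images of the incoming guards.
\item Every tested form is nonzero on the guards below its node, except for one node at the state $\test$. That node tests $x_n$, and $x_1>0$, $|x_n|\le x_1$ on the guards below it. Along $w_e$ it is met with $0<|x_n|<x_1$, except at the first edge of $w_e$ when $e$ leaves $\test$.
\end{enumerate}
\end{lemma}

\proof \emph{Slots.} The machine $U'$ contains the auxiliary edges of Lemma~\ref{le:rigid}. For $s\in\cS$ choose rational forms $h_s,y_s$ with $h_s>0>y_s$ on $\cC$. Let $\ell_s$ be the form which $U$ tests at $s$; if there is none, omit all conditions on $\ell_s$ below. A generic choice makes each of the lists
\[
h_s,\ y_s,\ h_{s'}A,\ y_{s'}A,\ h_{s''}BA,\ y_{s''}BA\qquad\text{and}\qquad h_s,\ y_s,\ h_{s'}A_e,\ y_{s'}A_e,\ x_1,\ \ell_s
\]
linearly independent, for every triangle and for every edge $e:s\to s'$ of $U$ with $s'\in\cS$. This is possible because the states in each list are distinct.

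For a positive integer $j$, \emph{slot} $j$ at $s$ is the open set $\{h_s>0,\ |y_s/h_s-j|<1/3\}$. Give each auxiliary edge its own slot at its initial state. The decision tree at $s$ compares $y_s/h_s$ with finitely many rational thresholds, by testing forms $y_s-ah_s$. It sends each of these slots to its auxiliary edge. On the branch $y_s<0$ it tests $\ell_s$, and so selects an edge $e$ of $U$. If $e$ leads to $\halt$, this leaf is $e$ itself and $w_e=e$. Otherwise the leaf is the entry to a subroutine, which we now construct.

\emph{Rank two maps.} Fix $e:s\to s'$, and let $f=(s,s',A_e)$. We let $\tau$ range over the triangles and one extra index $0$. For a triangle put $T_\tau=T_{f,\tau}$. Put $T_0=-\mathrm{id}$ and $\pi'_0=f$. In all cases let $\pi'_\tau$ lead from $a_\tau$ to $b_\tau$ with matrix $B_\tau$. Reserve at $b_\tau$ a slot $j_\tau$ used for no other purpose.

By linear independence there is a rational vector $p'_\tau$ which follows $\pi'_\tau$ through the slots and arrives at $b_\tau$ with $h_{b_\tau}>0$ and $y_{b_\tau}=j_\tau h_{b_\tau}$. For a triangle there is a vector $p_\tau$ which does the same along $\pi_\tau$. Likewise there is a vector $p_0$ for which $A_ep_0$ satisfies the arrival condition with index $0$, and which lies in
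\[
\Omega=\{h_s>0>y_s,\ \ 0<\pm\ell_s<x_1\},
\]
the sign being the one that selects $e$. For each $\tau$ the vectors $p_\tau,p'_\tau$ are independent, since $y_{a_\tau}/h_{a_\tau}$ separates them.

The form $\alpha=(j_0h_{s'}-y_{s'})A_e$ is positive on $K_e$, because $A_eK_e\subset\cC$. It vanishes at $p_0$ and $p'_0$. For a small rational $\theta>0$ put
\[
\Pi_\tau x=\alpha(x)\,p_\tau+\theta h_s(x)\,p'_\tau .
\]
Then $\Pi_\tau K_e$ is as close as we like to the ray of $p_\tau$, while $\Pi_\tau\Pi_0K_e$ is exactly the ray of $p'_\tau$. Choose a cone $K'\subset\Omega$ containing $\Pi_0K_e$ in its interior, so small that every $\Pi_\tau K'$ is close to the ray of $p'_\tau$.

Apply Lemma~\ref{le:sums} to the cone $K_e\cup K'$, the matrix $\Pi_\tau$, the forms $h_{b_\tau}B_\tau$ and $(y_{b_\tau}-j_\tau h_{b_\tau})B_\tau$, and the map $T_\tau$. With small enough neighborhoods we obtain sets $\cG_\tau$ with $\sum_{g\in\cG_\tau}g^*=T_\tau$, such that each $g\in\cG_\tau$ has three properties.
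\begin{itemize}
\item The cone $gK'$ follows $\pi'_\tau$.
\item The cone $gK_e$ follows $\pi_\tau$ if $\tau$ is a triangle, and lies in $K'$ if $\tau=0$.
\item The cone $B_\tau g(K_e\cup K')$ lies in slot $j_\tau$, within a subinterval belonging to $g$ alone.
\end{itemize}

\emph{The subroutine.} List the pairs $(\tau,g)$ with $g\in\cG_\tau$ as $i=1,\ldots,l$, and create states $r_0,\ldots,r_l$ without tests. The entry edge goes from $s$ to $r_0$ with matrix $1$. The $i$-th \emph{call} goes from $r_{i-1}$ to $a_\tau$ with matrix $g$. The $i$-th \emph{return} goes from $b_\tau$ to $r_i$ with matrix $(B_\tau g)^{-1}$, and it is selected on the subinterval of $g$. The exit edge goes from $r_l$ to $s'$ with matrix $A_e$.

A vector $x\in K'$ at $s$ enters the subroutine. Each call sends it along $\pi'_\tau$, each return restores it, and it exits as $A_ex$. Call this path $w'$. A vector $x\in K_e$ also enters the subroutine. A call with $\tau\ne0$ sends it along $\pi_\tau$. A call with $\tau=0$ places $gx\in K'$ at $s$. From there it follows the whole path $w'$ and arrives at $s'$ as $A_egx$, which lies in the subinterval of $g$. So in every case the return restores $x$, and finally it exits as $A_ex$. This path is $w_e$.

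Let $O$ be the contribution to the error of the entry, calls, returns and exit in one pass through the subroutine. It is the same for both paths. By (\ref{eq:cocycle}),
\[
\err(w')=O+\sum_{\tau\ne0}T_\tau\err(\pi'_\tau)+T_0E_f,\qquad
\err(w_e)=O+\sum_{\tau\ne0}T_\tau\err(\pi_\tau)+T_0\err(w').
\]
Since $T_0=-\mathrm{id}$, the term $O$ cancels, and Lemma~\ref{le:rigid} gives
\[
\err(w_e)=E_f+\sum_{\tau\ne0}T_{f,\tau}\big(\err(\pi_\tau)-\err(\pi'_\tau)\big)=A_e^*Y_{s'}-Y_s .
\]

Define the guard of each edge of $U'$ as the union of the finitely many cones which traverse it along the paths $w_e$. Place the thresholds strictly between the intervals in use. Property 2 holds with the form $h_s$, both at $s$ and at the states $r_i$ of the subroutines entered from $s$. Property 3 holds because the zero tests of $U$ are strict on their guards and $K'\subset\Omega$. \qed

\subsection{Running $U'$ on the interpreter}

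Call $g\in\Gamma$ \emph{good} for a cone $K$ if every $x\in gK$ satisfies
\[
x_1>0,\qquad 1/2<x_j/x_1<2\ \ (j\in I),\qquad|x_i|<4x_1\ \ (i\notin I).
\]
The coordinates in $I$ can then serve as counters while they also carry data.

\begin{lemma}\label{le:frames}
If $g$ and $g'$ are good for $K$, then a sequence of instructions transforms $g$ into $g'$ through matrices which are all good for $K$.
\end{lemma}

\proof Suppose first that $g$ and $g'$ have the same rows in $I$. Then $g'g^{-1}$ is a word in the instructions other than swaps. Multiply all rows outside $I$ by $2^{-N}$, apply the correspondingly conjugated word, and scale back. For large $N$ the rows outside $I$ remain small on $K$ while the word is applied. The only conjugated letters which are not instructions are $x_i\leftarrow x_i\pm2^{-N}x_j$ with $j\in I$. Using a third coordinate $k\notin I$, replace such a letter by
\[
x_k\leftarrow x_k+x_j,\quad x_i\leftarrow x_i\pm2^{-N}x_k,\quad x_k\leftarrow x_k-x_j,\quad x_i\leftarrow x_i\mp2^{-N}x_k .
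\]
The second and fourth steps are done by halving $x_k$ $N$ times, adding or subtracting, and doubling back. All intermediate matrices are good.

In general let $\xi=(\xi_1,\ldots,\xi_\mu)$ and $\xi'$ be the rows of $g$ and $g'$ in $I$. They lie in a direct summand of $R^n$ of rank at most $2\mu$. As $n\ge4\mu$, a basis of a complement contains forms $\phi_1,\ldots,\phi_{2\mu}$. For a large power of two $N$ and $0\le k\le N$, define a tuple $\zeta^k$ by
\[
\zeta^k_j=(1-k/N)\xi_1+(k/N)\xi'_1+N^{-1}\phi_{j}\quad(k\text{ even}),
\]
with $\phi_{\mu+j}$ in place of $\phi_j$ for odd $k$. Any two consecutive tuples of the sequence $\xi,\zeta^0,\ldots,\zeta^N,\xi'$ together form part of a basis of $R^n$. For large $N$, any tuple obtained by choosing each entry from one of the two satisfies the inequalities required of the rows in $I$. By the first case we can load the next tuple into rows $\mu+1,\ldots,2\mu$, with the remaining rows small. We then swap it into $I$ one row at a time. A final application of the first case reaches $g'$. \qed

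Let $K_*$ be the cone on which $|x_j-x_1|\le x_1/4$ for $j\in I$ and $|x_i|\le2x_1$ for $i\notin I$.

\begin{prop}\label{pr:self}
There are matrices $S_s\in\Gamma$ for $s\in\cS$, matrices $Y_s$ linear in the errors of $U$, and for each edge $e:s\to s'$ of $U$ a path $\hat e$ in $U$ starting at $\home$, with the following properties.
\begin{enumerate}
\item If $s'=\halt$, then $\hat e$ ends at $\halt$. Otherwise it ends at $\home$, and
\[
A_{\hat e}=S_{s'}A_eS_s^{-1},\qquad S_s^*\err(\hat e)=A_e^*Y_{s'}-Y_s .
\]
\item For $x\in K_e$ the path $\hat e$ is an unperturbed run from $S_sx$. Its vectors lie in the interiors of their guards, with one exception when $e$ leaves $\test$. The exception is a visit to $\test$ with a vector in the interior of $\cC$ which has the same ratio $x_n/x_1$ as $x$.
\item There are an integer $c_*$ and a path $\omega$ from $\home$ to $\home$ such that the following holds for $x\in K_*$. Started from $x$ with its second coordinate divided by $16^{c_*}$, the path $\omega$ is an unperturbed run in the interiors of the guards, and it ends with the vector $S_{\main}x$.
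\end{enumerate}
\end{prop}

\proof For each state $s\ne\halt$ of $U'$ choose $F_s\in\Gamma$ which is good for the union of the cones in Lemma~\ref{le:cancel}(2). To do so, take a primitive integer form $h$ positive on this union and extend it to a basis $h,\phi_2,\ldots,\phi_n$. Use the rows $h$, then $h+2^{-N}\phi_j$ for $1<j\le\mu$, then $2^{-N}\phi_i$ for $i>\mu$.

We translate $U'$ into a flowchart, in which the configuration $(s,x)$ is represented by the vector $F_sx$ at a node assigned to $s$. The flowchart descends the decision tree of $s$. Suppose the current node tests $\ell$, which we scale to be integral, and let $K$ be the union of the guards below it. By Lemma~\ref{le:frames} we may pass to any matrix which is good for $K$, and then test $x_n$. At an ordinary node, keep the rows in $I$ and take the last row to be $2^{-N}(\ell+2^{-N}\phi)$. Here $\phi$ is a basis vector of a complement to a summand containing $\ell$ and the rows in $I$. Complete the basis with small rows. For large $N$ the test gives the sign of $\ell$, with $0<|x_n|<x_1$. At the exceptional node of Lemma~\ref{le:cancel}(3), use the rows
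\[
x_1,\qquad x_1+2^{-N}x_j\ \ (1<j\le\mu),\qquad2^{-N}x_i\ \ (\mu<i<n),\qquad x_n,
\]
which preserve $x_n/x_1$. At a leaf $f:s\to s'$, stop if $s'=\halt$. Otherwise pass to $F_{s'}A_f$, which is good for $K_f$, and go to the node of $s'$. Finally, add a chain of instructions which leads from the identity matrix to $F_{\main}$ through matrices good for $K_*$, and ends at the node of $\main$. Let $c_*$ be the number of the first node of this chain.

When the interpreter executes this flowchart, its vector always has the form $\Delta gx$. Here $g$ is good, and $\Delta$ is the diagonal matrix with entry $16^{-k}$ for each of the interpreter's counters having value $k$, and $1$ elsewhere. Such a vector is in the interior of $\cC$. A zero counter has $x_j/x_1>1/2$ and a nonzero counter has $x_j/x_1<1/8$, so the zero tests are correct and interior. Each instruction commutes with $\Delta$ when it is applied, because the counter it involves has been emptied.

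Let $S_s=\Delta_sF_s$, where $\Delta_s$ puts the number of the node of $s$ into counter $2$. Each edge $f:s\to s'$ of $U'$ is thus executed by one fixed path $\iota(f)$ of $U$, with matrix $S_{s'}A_fS_s^{-1}$ if $s'\ne\halt$. Let $\hat e=\iota(w_e)$, and give $f$ the error $E_f=S_s^*\err(\iota(f))$. Then (\ref{eq:cocycle}) gives $S_s^*\err(\hat e)=\err(w_e)$. Parts 1 and 2 now follow from Lemma~\ref{le:cancel}. For part 3, let $\omega$ be the execution of the added chain. \qed

\subsection{Proof of Theorem \ref{th:machine}}

Constants denoted by $C$ depend only on the objects just constructed. Let $U_0$ be an $\eps_0$-perturbation of $U$, with $\eps_0=c16^{-m}$. Given an $\eps_k$-perturbation $U_k$, put $\tilde S_s=S_s(1+Y_s)$, with $Y_s$ computed from the errors of $U_k$. Let $U_{k+1}$ have the matrices $\tilde S_{s'}^{-1}\tilde A_{\hat e}\tilde S_s$, where $\tilde A_{\hat e}$ is the product along $\hat e$ in $U_k$. Edges into $\halt$ keep their unperturbed matrices. By Proposition~\ref{pr:self}(1), $U_{k+1}$ is a $C\eps_k^2$-perturbation of $U$. For small $c$ we may therefore take
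\[
\eps_k=32^{-k}\eps_0 .
\]

Define the \emph{slack} of a run as the infimum of $\min(|x_n|/x_1,\,1-|x_n|/x_1)$ over its visits to $\test$. By Proposition~\ref{pr:self}(2) and compactness, there is $\eta_0>0$ with the following lifting property. Suppose $e_1e_2\ldots$ is a run of $U_{k+1}$ from $(s,x)$ with slack at least $\eta\in[\eta_0/2,\eta_0]$. Then $\hat e_1\hat e_2\ldots$ is a run of $U_k$ from $(\home,\tilde S_sx)$ with slack at least $\eta-C\eps_k$. Indeed, by the definition of $U_{k+1}$, the lifted run starts $\hat e_{t+1}$ at exactly $\tilde S_{s_t}x_t$, where $(s_t,x_t)$ is the configuration of $U_{k+1}$ after $t$ edges. Within $\hat e_{t+1}$ its direction is within $C\eps_k$ of that of the unperturbed run from $S_{s_t}x_t$. We also take $\eta_0$ so small that the perturbed runs along $\omega$ have slack at least $\eta_0$.

Let $x^{(m)}$ have $x_1=1$ and $x_j=16^{-c_j}$. Here the counter values $c_j$ describe the initial configuration of $M$ on input $m$ and the constant $c_*$, and the unused ones are zero. We perform round $k=0,1,\ldots$ in the machine $U_k$. Unless it halts, we follow it by $\omega$, still in $U_k$. By Proposition~\ref{pr:self}(3) the result is $(\home,\tilde S_{\main}x')$, where $x'$ is the outcome of the round with counter $2$ cleared, multiplied by a positive scalar and by a matrix $1+O(\eps_k)$. We then start round $k+1$ in $U_{k+1}$ from $(\main,x')$.

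To justify this, write $x_j/x_1=16^{-c_j}(1+z_j)$, where $c_j$ is the intended counter value. Unperturbed counter operations do not change $z_j$. Round $k$ has at most $C$ edges, and during it $c_j\le m+k+C$. So the round and the passage to $x'$ change $z_j$ by at most $C16^{m+k}\eps_k=Cc\,2^{-k}$. Initially $|z_j|\le Cc$. For small $c$ we get $|z_j|\le1/10$ at all times. Hence every round is a run, it simulates the intended step of $M$, and the hypothesis of Proposition~\ref{pr:self}(3) holds after it.

Now fix $k$. Lift round $k$ to $U_{k-1}$ and append it to round $k-1$ and $\omega$. Lift the result to $U_{k-2}$, and continue down to $U_0$. We obtain a run of $U_0$ from $(\main,x)$ with slack at least $\eta_0-C\sum_k\eps_k\ge\eta_0/2$. These paths depend only on $m$ and $k$, and each properly extends the previous one. They reach $\halt$ if and only if $M$ halts. The slack and the guards of the zero tests give the margin $\gamma$. \qed

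\section{Embedding the machine into a random walk}\label{sec:embed}

This section proves Proposition~\ref{pr:inner}. Use $x_1$ and $6x_1+x_i$, $i\ge2$, as new coordinates on $\R^n$. Every vector in $\cC$ then has all its coordinates positive and comparable to its norm, and $x^{(m)}\in[1,7]^n$. Add a state $\start$ with an identity edge to $\main$. At states without a test put $\ell_s=x_1$. Let $\chi$ be twice the largest condition number of the matrices $A_e$. Fix an integer $G$ such that $\|GA_ex\|\ge4(2\chi)^3\|x\|$ for all $e$ and $x$.

\subsection{The walk $p^\circ$}

Each state $s\ne\halt$ receives two blocks of coordinates,
\[
X_s=(y_1,\ldots,y_n,z_1,\ldots,z_n),\qquad W_s=(w_1,\ldots,w_n,w_+,w_-).
\]
The block $X_{\halt}$ is a single coordinate, and $\Lambda^*=X_{\halt}$. There are also two starter coordinates $o,o'$ and the reset. The walk \emph{represents} $(s,x)$ if $y=x$ in the block $X_s$ and all other coordinates are at most $\|x\|^{2/3}$.

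The motion is divided into \emph{phases}. A phase $\varphi$ has a base $B_\varphi$, a support $\Lambda_\varphi\supset B_\varphi$, and a velocity $v_\varphi$ which vanishes outside the support. It ends when a base coordinate reaches zero. Fix a small rational $\theta>0$, so that all velocities below lie in $[-1,1]$.
\begin{itemize}
\item A \emph{transfer} from a list $a_1,\ldots,a_k$ into a block, with a strictly positive rational matrix, consists of $k$ phases. In the $j$-th, $a_j$ has velocity $-\theta$ and the block has velocity $\theta$ times the $j$-th column. The support consists of $a_j,\ldots,a_k$ and the block. The base is the list if $j=1$, and the whole support if $j>1$.
\item A \emph{race} is one phase, in which two coordinates of a block have velocity $-\theta$. Its base and support consist of the coordinates of the block not eliminated by earlier races.
\end{itemize}
A step of the machine from $(s,x)$ is carried out as follows. We use the fact that every matrix is a difference of two strictly positive ones.
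\begin{enumerate}
\item Transfer $y$ into $W_s$, so that $w=Px$ and $w_+-w_-=\ell_s(x)$. Here $P$ is a fixed positive invertible matrix.
\item Race $w_+$ against $w_-$. The survivor determines an edge $e:s\to s'$.
\item Transfer $w_1,\ldots,w_n$ and then the survivor into $X_{s'}$, so that $y-z=GA_eP^{-1}w$. The survivor contributes equally to $y$ and $z$.
\item Race $y_i$ against $z_i$ for $i=1,\ldots,n$. Each $z_i$ is eliminated, leaving $y=GA_ex$.
\end{enumerate}
If $s'=\halt$, item 3 uses any positive matrix. It is followed by an endless phase with base and support $\Lambda^*$ and velocity $+1$.

The intervals $\{\Lambda:B_\varphi\subset\Lambda\subset\Lambda_\varphi\}$ are pairwise disjoint. On the interval of $\varphi$ the walk $p^\circ$ has velocity $v_\varphi$.

The input enters only at the start. Fix $m_0\notin H$ and a large integer $C_1$, depending on $\eta$ only, and put
\[
N=2^{C_1(m+1)},\qquad\eps^\circ=N^{-3}.
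\]
From the origin, $o$ becomes $1$ with probability $\rho$, and otherwise $o'$ does. On the faces consisting of $o$ and any subset of the coordinates $y$ of $X_{\start}$, the vector $y$ has velocity $x^{(m)}/7$ and $o$ has velocity $-1/N$. The same holds for $o'$, with $m_0$ in place of $m$. On every face not yet mentioned, all positive coordinates decrease by one and the others stay at zero. In particular, the reset behaves as required.

\subsection{The perturbed walk}

Fix an $\eps$-perturbation of $p^\circ$, with $\eps=\eps^\circ$. The constants below do not depend on $m$, on $C_1$ or on the perturbation. The point of the next lemma is that the effect of the faults is exactly linear, up to fluctuations of lower order. Its proof uses the induced chains of \cite{FMM}.

\begin{lemma}\label{le:step}
There are matrices $\tilde A_e=GA_e+O(\eps)$, depending only on the edge $e:s\to s'$ of $U$ and on the perturbed walk, with the following property. Suppose the walk represents $(s,x)$, where $x\in K_e$, $|\ell_s(x)|\ge\gamma\|x\|$, and $L=\|x\|$ is large. If $s'\ne\halt$, then with high probability it comes to represent $(s',x')$ with
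\[
x'=\tilde A_ex+O(L^{2/3}),
\]
without visiting $\Lambda^*$. If $s'=\halt$, then with high probability it spends at least the fraction $0.99$ of $[0,t]$ on $\Lambda^*$ for all large $t$.
\end{lemma}

\proof Let $\varphi$ be one of the phases involved. We first find a sum $V$ of the coordinates outside $\Lambda_\varphi$, with positive weights, whose drift is uniformly negative on every face $\Lambda\supset B_\varphi$ with $\Lambda\not\subset\Lambda_\varphi$. No starter face contains $B_\varphi$. Faces on which all positive coordinates decrease cause no difficulty. So suppose that $\Lambda$ belongs to the interval of a phase $\psi\ne\varphi$, whence $B_\varphi\subset\Lambda_\psi$.

If $B_\varphi$ meets two blocks, then $\psi$ is an earlier phase of the same transfer. Outside $\Lambda_\varphi$ it decreases one coordinate and increases none. If $B_\varphi$ lies in a single block, then $\psi$ is an earlier race in that block, with the same effect, or a phase of a transfer into that block. In the last case $\psi$ increases only coordinates of the block. It also drains a coordinate of another block, which is outside $\Lambda_\varphi$ because no edge joins a state to itself. So it suffices to use weight $1$ on the block and a large weight elsewhere. For small $\eps$ the drift of $V$ remains negative after the perturbation, and it is $O(\eps)$ when $V=0$.

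Treat the coordinates in $\Lambda_\varphi$ as permanently positive. The other coordinates then form a Markov chain, whose excursions from $0$ are independent and identically distributed, with uniformly exponential tails. Let $\tilde v_\varphi$ be the mean displacement of the walk over an excursion, divided by the mean duration. This vector vanishes outside $\Lambda_\varphi$. An excursion which does not begin with a fault is a single step with mean $v_\varphi$. Hence $\tilde v_\varphi=v_\varphi+O(\eps)$.

Now start the phase with base coordinates of order $L$ and $V=O(L^{2/3})$. The coordinates in $\Lambda_\varphi\setminus B_\varphi$ have uniformly positive drift when $V=0$. By (\ref{eq:d2}), with high probability they are positive from some time $O(L^{2/3})$ until the phase ends. From that time on the walk agrees with the one just considered. Bernstein's inequality for the excursions gives, with high probability,
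\[
Q(t)=Q(0)+t\tilde v_\varphi+O(L^{2/3})
\]
throughout the phase, on any horizon $O(L)$. By (\ref{eq:d1}), a phase of length of order $L$ ends with $V=O(L^{0.6})$.

Motion with velocity $\tilde v_\varphi$ until coordinate $i$ vanishes is the linear map $q\mapsto q+q_i\tilde v_\varphi/|\tilde v_{\varphi,i}|$. For the unperturbed velocities, the hypotheses on $x$ ensure that each phase of the step has length of order $L$. They also ensure that it ends with the intended coordinate at zero and with all other coordinates of its support of order $L$. For small $\eps$ the same holds for the velocities $\tilde v_\varphi$, so the walk passes through the same phases. Let $\tilde A_e$ be the composition of the corresponding linear maps. In each of these phases some base coordinate outside $\Lambda^*$ is positive. This proves the first assertion.

In the endless phase, (\ref{eq:d2}) bounds the time spent off $\Lambda^*$ by $O(L^{2/3}+\eps t+(L+t)^{0.6})$, as long as the coordinate $X_{\halt}$ is positive. This coordinate starts at order $L$ and has drift close to $1$ on $\Lambda^*$. So with high probability it never vanishes, and the second assertion follows. \qed

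\proofof{Proposition \ref{pr:inner}} Suppose the starter $o$ is chosen. The case of $o'$ is the same, with $m_0$ in place of $m$. The following events have probability tending to one as $C_1\to\infty$, uniformly in $m$. The starter stays at $1$ for a time $t\in[N^{1/2},N^2]$, during which $y$ reaches $tx^{(m)}/7+O(t^{2/3})$. The step from $\start$ to $\main$ takes $O(N^2)$ further time units, and no fault occurs up to its end. By Azuma's inequality the walk then represents $(\main,x_0)$. Here $\|x_0\|$ is at least of order $N^{1/2}$, and $x_0$ is within relative distance $O(N^{-1/6})$ of a positive multiple of $x^{(m)}$.

For large $C_1$ the matrices $\tilde A_e$ form a $c16^{-m}$-perturbation of $U$. Let $e_1e_2\ldots$ be the path given by Theorem~\ref{th:machine}, and put $\Phi_k=\tilde A_{e_k}\cdots\tilde A_{e_1}$. We show by induction that the walk follows this path, representing vectors $x_k$ with $\|x_k\|\ge(2\chi)^{3k}\|x_0\|$, as long as the events of Lemma~\ref{le:step} occur.

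Put $\xi_k=\Phi_k^{-1}x_k$. The condition number of $\Phi_k$ is at most $\chi^k$. So each completed step satisfies
\[
\frac{\|\xi_{k+1}-\xi_k\|}{\|\xi_k\|}\le C\chi^{k+1}\|x_k\|^{-1/3}\le C\chi\,2^{-k}\|x_0\|^{-1/3}.
\]
Hence every $\xi_k$ is within relative distance $O(N^{-1/6})$ of a positive multiple of $x^{(m)}$. For large $C_1$ this is within the tolerance of Theorem~\ref{th:machine}. Thus $x_k=\Phi_k\xi_k$ is the $k$-th vector of a run along $e_1e_2\ldots$\,. It therefore lies in $K_{e_{k+1}}$ with margin $\gamma$, and Lemma~\ref{le:step} applies again. The choice of $G$ gives the required growth, which closes the induction.

The failure probabilities are $O(\exp(-\|x_k\|^{1/10}))$, and their sum tends to zero as $C_1\to\infty$. So, outside an event of probability at most $\eta$, the walk satisfies conclusion 1 if the chosen input is in $H$, and never visits $\Lambda^*$ otherwise. Apart from $N$, $x^{(m)}$ and $\rho$, the construction uses only finitely many fixed rational data. Hence $p^\circ$ and $\eps^\circ$ are computable, and $D$ does not depend on $m$. \qed

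\section{Conclusions}\label{sec:concl}

The undecidability of constrained random walks is not confined to degenerate or critical parameters. In one fixed dimension, positive recurrence, transience and finiteness of the stationary mean encode the halting problem on open sets of walks with all admissible jumps present. The generic classifications known in low dimensions therefore have no effective extension to all dimensions, and no effective family of Lyapunov functions covers the interior of the stability region.

Our dimension $d$ is very large and we have not estimated it. It would be interesting to find the smallest dimension in which stability fails to be decidable almost everywhere. The theorems also say nothing about the size of the boundary of the stability region, which may still have measure zero. Finally, we do not know whether reflected Brownian motion in an orthant, which has far fewer parameters than a walk of the same dimension, admits a reduction onto open sets.

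\end{document}
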